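# Distinction and functoriality for regular supercuspidal $L$-packets on arbitrary symmetric spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** In this article, we compute the multiplicity of every member of a regular supercuspidal $L$-packet on every $p$-adic symmetric space $X=G/G^\vartheta$, in terms of its enhanced Langlands parameter. Here $G$ is any tamely ramified reductive group, and $p$ is odd and prime to the order of the Weyl group. The multiplicity vanishes unless $\vartheta$ is quasi-split and the parameter lifts to the $L$-group of $X$. If $X$ has no spherical root of type $N$, it counts the lifts on whose centralizer the enhancement equals an explicit character built from symplectic root numbers. We also obtain the exact formula in the presence of roots of type $N$, which the general conjectures exclude. The examples include Galois pairs, unitary Friedberg–Jacquet periods and the split involutions of $G_2$ and $E_8$.

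## 1 Introduction

Let $G$ be a connected reductive group over a $p$-adic field $F$, let $\vartheta$ be an $F$-involution of $G$, and put $H=G^\vartheta$ and $X=G/H$. For an irreducible smooth representation $\pi$ of $G(F)$, set
$$m(\pi,X)=\dim\mathrm{Hom}_{G(F)}(\pi,C^\infty(X(F)))=\sum_{y\in G(F)\backslash X(F)}\dim\mathrm{Hom}_{H_y(F)}(\pi,\mathbb 1),$$
where $H_y$ is the stabilizer of $y$. A basic problem of the relative Langlands program is to compute this number from the enhanced Langlands parameter $(\phi,\eta)$ of $\pi$.

Sakellaridis and Venkatesh [SV17] predict that the spectrum of $X$ comes from a dual group $\widehat G_X$. For Galois pairs, Prasad [Pra15] conjectures an exact formula, which is a sum over the lifts of $\phi$. For other spaces, root numbers are expected to enter; see [PTB11], [WZ23], [BZSV24], and [Les24] for the role of the rational form of $X$. The frameworks of [SV17] and [BZSV24] exclude spherical roots of type $N$. For symmetric spaces this is a severe restriction: among quasi-split involutions of absolutely simple groups, only the inner ones of type $A$ can avoid such roots.

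On the representation side, Hakim and Murnaghan [HM08] reduce the distinction problem for tame supercuspidal representations to finite fields, where Lusztig's work [Lus90] applies. For Kaletha's regular supercuspidal representations [Kal19], Zhang [Zha20] and Hakim [Hak18] obtain in this way a criterion and a formula involving orbits of involutions and auxiliary quadratic characters. For $\mathrm{GL}_n/\mathrm O_n$ the multiplicity is $0$ or $4$ [Hak13, Zou20], and Hakim asks in [Hak18] for a result of this kind for general symmetric spaces. Wang [Wan22] compares the formula with Kaletha's $L$-packets for Galois pairs. He reduces Prasad's conjecture to an identity between four quadratic characters, and proves that identity for unramified quadratic extensions and for some groups of type $A$.

We solve the problem for all involutions, under the assumptions of Section 2.2. A regular supercuspidal parameter $\phi$ determines a torus $T$ and a character $\theta$ of $T(F)$, and $\eta$ is a cohomology class with values in $T$. In Section 4 we attach to a quasi-split involution an $L$-group ${}^LG_X$ and a cohomology class $\nu_X$ with values in the center of $G$.

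**Theorem 1** (Theorem 4.3.3). *Let $\pi$ have enhanced parameter $(\phi,\eta)$, with $\phi$ regular supercuspidal. Then $m(\pi,X)=0$ unless $\vartheta$ is quasi-split and $\phi$ lifts to ${}^LG_X$. If both conditions hold, the lifts determine a single involution $\vartheta$ of $T$. Put $N(t)=t\vartheta(t)^{-1}$ and $A=N(T)$. Then*
$$m(\pi,X)=\begin{cases}[A(F):N(T(F))]&\text{if }N(\eta)=\nu_X\text{ and }\theta|_{T^\vartheta(F)}=\mathfrak e,\\ 0&\text{otherwise,}\end{cases}$$
*where $\mathfrak e$ is the explicit quadratic character (4.3.1), which depends only on $(\phi,\eta)$ and the involution of $T$.*

**Theorem 2** (Theorem 8.2.2). *If $\vartheta$ is quasi-split and $X$ has no root of type $N$, then*
$$m(\pi,X)=\sum_{\phi_X}\dim\mathrm{Hom}_{S^+_{\phi_X}}(\eta,\varepsilon_X).$$
*The sum runs over the lifts of $\phi$ to ${}^LG_X$, and $\varepsilon_X$ is the root number character (8.2.1).*

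Theorem 1 also gives simple answers in type $N$. For the split involution of $G_2$ or $E_8$, either no member of the packet occurs on $X$, or exactly the members with $\eta^2=1$ occur, each with multiplicity $|S_\phi[2]|$. We do not treat non-regular parameters.

The overall strategy comes from [Wan22], as do the comparison of characters through biquadratic extensions and the use of a Kostant section (see also [KR71]). Three further steps are needed. We evaluate the product of the auxiliary characters for an arbitrary involution, and find that the toral invariants of the real roots survive. We identify the $\chi$-data whose Langlands–Shelstad embeddings factor through ${}^LG_X$. Finally, we show that the relevant points of $X$ form a single torsor under $A$, and we compute its class.

Section 3 recalls Kaletha's packets, and Section 4 states the main theorem. Section 5 reduces the multiplicity to tori. The three steps above occupy Sections 6, 7 and 8. Section 9 contains the examples.

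## 2 Notations and conventions

### 2.1 Notations

The field $F$ is a finite extension of $\mathbb Q_p$, with residue field $k$ and normalized valuation $\mathrm{val}$. We write $\Gamma\supset W_F\supset I\supset P$ for the Galois, Weil, inertia and wild inertia groups. A bar over a unit denotes its reduction. Fix an additive character $\psi$ that is trivial on the maximal ideal of $O_F$ but not on $O_F$.

Let $G^*$ be the quasi-split inner form of $G$, with an $F$-pinning $(B_0,T_0,\{Y_\alpha\})$. Together with $\psi$, it determines a Whittaker datum $\mathfrak w$. The dual group has a $\Gamma$-stable pinning $(\widehat B,\widehat T,\{\widehat Y_\alpha\})$. The absolute Weyl group is $\Omega$, and $\widehat\alpha$ is the coroot of $\widehat G$ given by a root $\alpha$. For $y=gH\in X$, put $\vartheta_y=\mathrm{Ad}(g)\vartheta\mathrm{Ad}(g)^{-1}$.

For a root $\alpha$ of an $F$-torus, $F_\alpha$ and $F_{\pm\alpha}$ are the fields of definition of $\alpha$ and $\{\pm\alpha\}$. We write $k_\alpha$ and $e_\alpha$ for the residue field and ramification index of $F_\alpha$, and put $H_\alpha=d\alpha^\vee(1)$. The root is *symmetric* if $F_\alpha\ne F_{\pm\alpha}$. It is then called ramified or unramified according to the type of $F_\alpha/F_{\pm\alpha}$, whose nontrivial automorphism is $\tau$. Put $\Sigma=\Gamma\times\{\pm1\}$. The quadratic character of a cyclic group of even order is $\mathrm{sgn}$.

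Root numbers are taken at $1/2$ with respect to $\psi\circ\mathrm{tr}$. We use two facts about a character $\mu$ of $L^\times$.

* **(FQ)** [FQ73] If $L/L'$ is quadratic and $\mu|_{L'^\times}=1$, then $\varepsilon(\mu)=\mu(\Delta)$ for any nonzero $\Delta$ of trace zero in $L'$.
* **(D)** [Del73] If $\mu$ has depth $r>0$ and $\mu(1+u)=\psi(\mathrm{tr}(au))$ for $\mathrm{val}(u)\ge r$, then $\varepsilon(\mu\chi)=\chi(a)^{-1}\varepsilon(\mu)$ for tame $\chi$.

### 2.2 Assumptions on $p$

We assume that $G$ splits over a tame extension, that $p$ is odd, and that $p\nmid|\Omega|$. The hypotheses of [Kal19] then hold.

We will use the following standard consequence of $p\neq2$. If an involution acts compatibly on a pro-$p$ group $U$ and on a homogeneous space under $U$, then its fixed points in that space form exactly one orbit under its fixed points in $U$.

## 3 Local Langlands correspondence for regular supercuspidal parameters

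Unless another reference is given, the facts recalled here are from [Kal19, §§3–5].

### 3.1 The pair $(T,\theta)$

Let $\phi:W_F\to{}^LG$ be a regular supercuspidal parameter. Let $\widehat M$ and $C$ be the connected centralizers of $\phi(P)$ and $\phi(I)$. Then $C$ is a torus, and its centralizer in $\widehat M$ is a maximal torus of $\widehat G$, which we call *the torus of $\phi$*. We conjugate $\phi$ so that this torus is $\widehat T$.

The action of $\phi$ on $\widehat T$ defines a tame $F$-torus $T$, a root system $R\subset X^*(T)$, and a stable class of elliptic embeddings of $T$. All embeddings below belong to this class. The centralizer of $\phi$ is $S_\phi=\widehat T^\Gamma$.

A set of $\chi$-data $\chi$ for $R$ gives a homomorphism $s_\chi:W_F\to{}^LG$ [LS87, §2.6]. The cocycle $\phi s_\chi^{-1}$ corresponds to a character $\theta_\chi$ of $T(F)$. Multiplying $\chi$ by $\zeta$-data $(\zeta_\alpha)$ divides $\theta_\chi$ by
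$$\zeta(t)=\prod_{\alpha\in R_{\rm asym}/\Sigma}\zeta_\alpha(\alpha(t))\prod_{\alpha\in R_{\rm sym}/\Gamma}\zeta_\alpha(\delta_\alpha),\qquad \delta_\alpha/\tau\delta_\alpha=\alpha(t).\tag{3.1.1}$$
In particular, all tame $\chi$ give the same character of $T(F)_{0+}$.

For tame $\chi$, let $r_\alpha\ge0$ be the depth of $\theta_\chi\circ\mathrm{Nm}_{F_\alpha/F}\circ\alpha^\vee$, and put $R^0=\{\alpha:r_\alpha=0\}$. Inertia preserves a positive system in $R^0$, so $R^0$ has no ramified symmetric root. Choose $a$-data such that $a_\alpha$ is a unit for $\alpha\in R^0$, and such that for the other roots
$$\theta_\chi(\mathrm{Nm}_{F_\alpha/F}\,\alpha^\vee(1+u))=\psi(\mathrm{tr}(a_\alpha u))\qquad(\mathrm{val}(u)\ge r_\alpha).\tag{3.1.2}$$
Thus $\mathrm{val}(a_\alpha)=-r_\alpha$.

Kaletha's $\chi$-data $\chi'$ are trivial at asymmetric roots and unramified quadratic at unramified symmetric roots. At a ramified symmetric root, $\chi'_\alpha$ is tame and $\chi'_\alpha(2a_\alpha)=\varepsilon(\omega_{F_\alpha/F_{\pm\alpha}})$. Put $\theta=\theta_{\chi'}$. By regularity, $\theta|_{T(F)_0}$ has trivial stabilizer in the rational Weyl group $\Omega(F)$ of $T$.

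**Lemma 3.1.3.** *Let $\beta\in R^0$, and let $\lambda_\beta$ be the sum of the $I$-orbit of $\beta^\vee$. If $F'/F$ is unramified and splits the maximal unramified subtorus of $T$, then $\theta\circ\mathrm{Nm}_{F'/F}\circ\lambda_\beta$ is nontrivial on $O_{F'}^\times$.*

*Proof.* In a Howe factorization of $\theta$, the factors other than the depth-zero character $\theta_{-1}$ are invariant under $\Omega(R^0)(F)$ and trivial on the elements in question. So we may replace $\theta$ by $\theta_{-1}$. This gives a character of $T(F)_{0:0+}=\mathsf T(k)$, where $X_*(\mathsf T)=X_*(T)^I$. The $\lambda_\beta$ are the coroots of a reductive $k$-group with maximal torus $\mathsf T$ and Weyl group $\Omega(R^0)^I$. For this group $\theta_{-1}$ is in general position, hence non-singular [DL76, Corollary 5.18]. ∎

### 3.2 The members of the packet

Let $j:T\to G$ be an $F$-embedding, and let $x$ be the point of $j(T)$ in the reduced building. Let $J$ be the set of roots $\alpha$ for which $r_\alpha/2$ is a jump of the Moy–Prasad filtration of $\mathfrak g_\alpha(F_\alpha)$ at $x$. It is $\Sigma$-stable.

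For symmetric $\alpha$ and $0\ne Y\in\mathfrak g_\alpha(F_\alpha)$, write $[Y,\tau Y]=c_\alpha H_\alpha$ with $c_\alpha\in F_{\pm\alpha}^\times$. The toral invariant is $f_j(\alpha)=\omega_{F_\alpha/F_{\pm\alpha}}(c_\alpha)$. Define
$$s_j(\alpha)=\begin{cases}f_j(\alpha)&\alpha\text{ ramified},\\ -(-1)^{e_\alpha r_\alpha}f_j(\alpha)&\alpha\text{ unramified}.\end{cases}$$
The jumps of $\alpha$ are $\frac12\mathrm{val}(c_\alpha)+e_\alpha^{-1}\mathbb Z$. For ramified $\alpha$, the integer $e_\alpha r_\alpha$ is odd, since $\tau a_\alpha=-a_\alpha$. Hence, for symmetric $\alpha$,
$$\alpha\in J\iff \alpha\text{ is unramified and }s_j(\alpha)=-1.\tag{3.2.1}$$

Kaletha's quadratic character is a product $\epsilon_j=\prod\epsilon_{\mathcal O}$ over the orbits $\mathcal O=\Sigma\alpha$ in $R\setminus R^0$, where
$$\epsilon_{\mathcal O}(t)=\begin{cases}\mathrm{sgn}_{k_\alpha^\times}(\overline{\alpha(t)})&\alpha\in J\text{ asymmetric},\\ \mathrm{sgn}_{k_\alpha^1}(\overline{\alpha(t)})&\alpha\in J\text{ symmetric},\\ f_j(\alpha)&\alpha\text{ ramified symmetric and }\overline{\alpha(t)}=-1,\\ 1&\text{otherwise}.\end{cases}\tag{3.2.2}$$
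Here $k_\alpha^1$ is the norm-one subgroup. The member $\pi_j$ of the packet is obtained by Yu's construction from $(j(T),\theta\epsilon_j)$.

### 3.3 The internal parametrization

We use three properties of the splitting invariant in $H^1(F,T)$ of an $F$-embedding $T\to G^*$. The first two are in [LS87, §§2.2–2.3], and the third is [Kot99, Theorem 5.1].

* **(S1)** Multiplying the $a$-data by $(b_\alpha)$ multiplies the invariant by the class of $\sigma\mapsto\prod_{\alpha>0,\,\sigma^{-1}\alpha<0}\alpha^\vee(b_\alpha)$, for any positive system.
* **(S2)** The invariants of two embeddings $j,j'$ differ by $\mathrm{inv}(j,j')$.
* **(S3)** If $Y\in\mathrm{Lie}(T)(F)$ is regular and $dj(Y)$ lies in the Kostant section of the pinning, the invariant of $j$ for the $a$-data $d\alpha(Y)$ is trivial.

Let $j_{\mathfrak w}:T\to G^*$ have trivial splitting invariant for the $a$-data of Section 3.1. This is the usual base point. For large $p$ it gives the $\mathfrak w$-generic member of the packet [Kal19, §6], [FKS23, §4.4].

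Realize $G$ as a rigid inner twist of $G^*$ by a cocycle $z\in Z^1(\mathcal E,Z\to G^*)$. Here $\mathcal E$ is the gerbe of [Kal16], and $Z$ is a finite $\vartheta$-stable central subgroup. For a pure inner twist one takes $Z=1$ and uses Galois cohomology. The enhancement of $\pi_j$ is
$$\eta=\mathrm{inv}(j_{\mathfrak w},j)\in H^1(\mathcal E,Z\to T)\cong\pi_0(S_\phi^+)^*,$$
where $S_\phi^+$ is the preimage of $\widehat T^\Gamma$ in the dual of $T/Z$. This Tate–Nakayama isomorphism is functorial in $Z\to T$.

## 4 The multiplicity formula for symmetric pairs

### 4.1 The $L$-group of $X$

Let $\bar\vartheta$ be the automorphism of the based root datum induced by $\vartheta$, and put $\iota=-w_0\bar\vartheta$, with $w_0$ the longest element of $\Omega$. Then $\iota^2=1$, and $\iota$ commutes with $\Gamma$.

We call $\vartheta$ *quasi-split* if over $\overline F$ it stabilizes a maximal torus and fixes none of its roots. In that case $-\vartheta$ preserves a positive system and acts on the corresponding based root datum by $\iota$. We assume in Sections 4.1 and 4.2 that $\vartheta$ is quasi-split.

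Put
$$\Lambda=(1+\iota)X^*(T_0),\qquad\Lambda^\flat=\Lambda+(\mathbb ZR)^\iota.$$
The lattice $\Lambda^\flat$ is generated by $\Lambda$ and the $\iota$-fixed roots. The space $X$ *has no root of type $N$* if $\Lambda=\Lambda^\flat$.

To each $\iota$-orbit of simple roots we attach a homomorphism $\mathrm{SL}_2\to\widehat G_{\rm sc}$. Its coroot is the sum of the orbit, and its raising operator is
$$\widehat Y_\alpha,\qquad \widehat Y_\alpha-\widehat Y_{\iota\alpha},\qquad\text{or}\qquad[\widehat Y_\alpha,\widehat Y_{\iota\alpha}],$$
according as $\iota\alpha$ is equal, orthogonal or adjacent to $\alpha$. The images generate a $\Gamma$-stable subgroup $\widehat G_X'$.

On a factor $\mathrm{SL}_{2n+1}$ flipped by $\iota$, this subgroup is $\mathrm{Sp}_{2n}$. On the remaining factors it is conjugate under $\widehat T$ to the fixed group of the pinned involution $\iota$. Hence $\widehat G'_X$ has maximal torus $\widehat T_{\rm sc}^\iota$ and Weyl group $\Omega^\iota$ [Ste68]. Moreover, each root of $\widehat G$ restricts to a root of $\widehat G_X'$ or to half of one.

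Put $\widehat A^\flat=\Lambda^\flat\otimes\mathbb C^\times$ and
$$\widehat G_X=(\widehat G'_X\rtimes\widehat A^\flat)/\widehat T_{\rm sc}^\iota,\qquad{}^LG_X=\widehat G_X\rtimes W_F\longrightarrow{}^LG.$$
This is an explicit form of the construction of [SV17, KS17]. A *lift* of $\phi$ is a $\widehat G_X$-conjugacy class of parameters $\phi_X:W_F\to{}^LG_X$ whose image is $\widehat G$-conjugate to $\phi$.

### 4.2 The class $\nu_X$

**Definition 4.2.1.** Let $T$ be an $F$-torus with a stable class of embeddings as a maximal torus of $G^*$. An *$\iota$-structure* on $T$ is an $F$-automorphism that is $\Omega$-conjugate to $\iota$.

We denote such a structure again by $\iota$. We put $\vartheta(t)=\iota(t)^{-1}$, $N(t)=t\iota(t)$ and $A=N(T)\cong T/T^\vartheta$. The group $Z_X=Z(G)\cap A$ does not depend on $T$ or on the structure.

Let $\vartheta_0$ be the $F$-involution of $G^*$ that acts on $T_0$ by $\bar\vartheta$ and sends $Y_\alpha$ to $-Y_{\bar\vartheta\alpha}$ for simple $\alpha$. An embedding $j_0:T\to G^*$ is *equivariant* if $\vartheta_0j_0=j_0\vartheta$.

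**Lemma 4.2.2.** *Let $T$ carry an $\iota$-structure.*

1. *There is an equivariant $F$-embedding $j_0$ whose splitting invariant is trivial for some $\iota$-invariant $a$-data.*
2. *Over $\overline F$, any two equivariant embeddings are conjugate under $(G^*)^{\vartheta_0}$.*
3. *Over $\overline F$, the involution $\vartheta$ of $G$ is conjugate to $\vartheta_0$.*

*Proof.* (1) Let $(e,2\rho^\vee,f)$ be the principal $\mathfrak{sl}_2$-triple of the pinning. The map $-\vartheta_0$ fixes $e$ and $f$, so it preserves the Kostant section $f+\mathfrak g^e$. This section maps isomorphically to $\mathrm{Lie}(T)/\Omega$, where $-\vartheta_0$ acts as $\iota$.

Since $\iota$ preserves a positive system, there is a regular $\iota$-fixed $Y\in\mathrm{Lie}(T)(F)$. The corresponding point $Y'$ of the section is rational and satisfies $\vartheta_0Y'=-Y'$. There is a unique embedding $j_0$ with $dj_0(Y)=Y'$. By uniqueness it is rational and equivariant. Now apply (S3).

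(2) Since $\iota$ permutes a basis of the cocharacter lattice, $T_{\rm sc}^\iota=N(T_{\rm sc})$. The same holds for $T_{\rm ad}$. Suppose that $j_0$ and $\mathrm{Ad}(g)j_0$ are equivariant, with $g\in G^*_{\rm sc}$. Then $g^{-1}\vartheta_0(g)$ lies in $j_0(T_{\rm sc})$ and is inverted by $\vartheta_0$. It therefore equals some $j_0(N(t))$, and $gj_0(t)$ is fixed by $\vartheta_0$.

(3) After conjugation, both involutions act by $-\iota$ on the same torus. They then differ by an element of $T_{\rm ad}^\iota=N(T_{\rm ad})$, so they are conjugate. ∎

By (3), we may replace the rigid inner twist by an isomorphic one for which $\vartheta=\vartheta_0$ over $\overline F$. Then $\mathrm{Ad}(z_\sigma)$ commutes with $\vartheta_0$. By (2), we can write $z_\sigma=h_\sigma j_0(t'_\sigma)$ with $h_\sigma\in H$. Hence
$$\nu_\sigma:=z_\sigma\vartheta_0(z_\sigma)^{-1}=N(t'_\sigma)\in Z_X.\tag{4.2.3}$$
We define $\nu_X\in H^1(\mathcal E,N(Z)\to Z_X)$ to be the class of this cocycle. Another choice in (3) changes it by a coboundary. It depends only on the pinning and on the rigidified pair $(G,\vartheta)$.

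### 4.3 Statement of the theorem

We return to the torus $T$ of $\phi$. Let $\vartheta$ be any $F$-involution of $T$ preserving the root datum, and put $\iota=-\vartheta$. A root is *real* if $\iota\alpha=\alpha$, and *complex* if $\iota\alpha\ne\pm\alpha$. Let $T^\flat\subset T^\vartheta$ be the common kernel of the real roots, and put $A^\flat=T/T^\flat$. For an $\iota$-structure, the dual torus of $A^\flat$ is $\widehat A^\flat$.

If $t\in T^\vartheta(F)$ and $\iota\alpha\in I\alpha$, then $\overline{\alpha(t)}=\pm1$. We may therefore define a quadratic character of $T^\vartheta(F)$ by
$$\mathfrak e_j(t)=\prod_{\substack{\alpha\in R_{\rm sym}/\Gamma\\ \alpha\text{ complex},\ \iota\alpha\in I\alpha}}\overline{\alpha(t)}\ \prod_{\substack{\alpha\in R_{\rm sym}/\Gamma\\ \alpha\text{ real},\ \alpha(t)=-1}}s_j(\alpha).\tag{4.3.1}$$
Its restriction $\mathfrak e^\flat$ to $T^\flat(F)$ does not depend on $j$. We call $\iota$ *compatible with $\theta$* if $\theta|_{T^\flat(F)}=\mathfrak e^\flat$.

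**Lemma 4.3.2.** *Suppose that $\iota$ is compatible with $\theta$.*

1. *We have $\theta\circ\iota=\theta$. In particular, at most one $\iota$-structure is compatible with $\theta$.*
2. *No $\beta\in R^0$ satisfies $\vartheta\beta\in I\beta$, and no root is fixed by $\vartheta$.*
3. *The $a$-data of Section 3.1 can be chosen $\iota$-invariant.*

*Proof.* (1) For $t\in T(F)$, the element $t\vartheta(t)$ lies in $T^\flat(F)$. If $\iota\alpha\in I\alpha$, then $\alpha(t\vartheta(t))=\alpha(t)/\iota\alpha(t)$ reduces to $1$. Hence $\theta(t\vartheta(t))=1$. The product of two compatible $\iota$-structures is an element of $\Omega(F)$ fixing $\theta$, so it is trivial.

(2) Suppose that $\beta\in R^0$ and $\vartheta\beta\in I\beta$. Then $\lambda_\beta$ and its Galois conjugates are fixed by $I$ and by $\vartheta$. They are therefore orthogonal to every $\alpha$ with $\iota\alpha\in I\alpha$. So $\mathrm{Nm}\,\lambda_\beta(O_{F'}^\times)$ lies in the kernel of $\mathfrak e^\flat$, contrary to Lemma 3.1.3. For $\beta\notin R^0$, part (1) and (3.1.2) show that $a_{\vartheta\beta}/a_\beta$ reduces to $-1$, so $\vartheta\beta\ne\beta$.

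(3) Outside $R^0$, replace $a_\alpha$ by $(a_\alpha+a_{\iota\alpha})/2$. For $\alpha\in R^0$, we need a unit that is fixed by the $\sigma\in\Gamma$ with $\sigma\alpha\in\{\alpha,\iota\alpha\}$ and negated by those with $\sigma\alpha\in\{-\alpha,\vartheta\alpha\}$. No element of the second kind lies in $I$, so such a unit exists. ∎

**Theorem 4.3.3.** *Let $\pi=\pi_j$ have enhanced parameter $(\phi,\eta)$.*

1. *If $\vartheta$ is not quasi-split, or if $\phi$ has no lift, then $m(\pi,X)=0$.*
2. *Let $\vartheta$ be quasi-split. Then $\phi$ has a lift if and only if $T$ has an $\iota$-structure compatible with $\theta$. This structure is unique.*
3. *For this structure, $m(\pi,X)=[A(F):N(T(F))]$ if*
$$\theta|_{T^\vartheta(F)}=\mathfrak e_j\qquad\text{and}\qquad N(\eta)=\nu_X\ \text{ in }H^1(\mathcal E,N(Z)\to A),$$
*and $m(\pi,X)=0$ otherwise.*

## 5 Hakim–Murnaghan's formula and the reduction to tori

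The result of this section is a version of those in [HL12], [Zha20] and [Hak18]. We give the proof because we need the exact depth-zero sign on all of $T^\vartheta(F)$.

### 5.1 Three known formulas

Identify $T$ with $j(T)$. Let $G^0\subset\dots\subset G^d=G$ be the twisted Levi sequence, with depths $r_i$, and put
$$K=G^0(F)_x,\qquad L=T(F)G^0(F)_{x,0},\qquad L_+=G^0(F)_{x,0+}.$$
Let $\mathsf G\supset\mathsf T$ be the reductive quotient of $G^0$ at $x$. Its roots correspond to the $I$-orbits in $R^0\cap J$.

A Howe factorization gives $\theta\epsilon_j=\mu\cdot\varphi|_{T(F)}$. Here $\mu$ has depth zero, and $\varphi$ is a character of $G^0(F)$ trivial on $G^0_{\rm sc}(F)$. Let $\kappa$ be Kaletha's extension to $L$ of the Deligne–Lusztig representation of $(\mathsf T,\mu)$.

Let $X^0$ be the set of $y\in X(F)$ such that $\vartheta_y$ stabilizes $x$ and each $G^i$, and such that $\varphi$ is trivial on $L_+\cap H_y$. For $y\in X^0$ and $g\in K\cap H_y$, put
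$$\epsilon_y^+(g)=\mathrm{sgn}_{k^\times}\det(g\,|\,\mathfrak W^{\vartheta_y}),\qquad \mathfrak W=\bigoplus_i\mathfrak g^{i+1}(F)_{x,\frac{r_i}2:\frac{r_i}2+}\big/\mathfrak g^{i}(F)_{x,\frac{r_i}2:\frac{r_i}2+}.$$
The theorem of Hakim and Murnaghan [HM08], in the form of [Hak17, Theorem 2.0.1 and §3.2], states that
$$m(\pi,X)=\sum_{y\in K\backslash X^0}\dim\mathrm{Hom}_{K\cap H_y}(\mathrm{Ind}_L^K(\kappa\otimes\varphi),\epsilon^+_y).\tag{5.1.1}$$
The weights in that reference disappear because we sum over points of $X$ rather than over involutions.

For a reductive $k$-group $\mathsf C$, put $\varsigma(\mathsf C)=(-1)^{\mathrm{rank}_k\mathsf C}$. For a maximal torus $\mathsf S$, the sign $\varsigma(\mathsf C)\varsigma(\mathsf S)$ is $-1$ to the number of symmetric Frobenius orbits of roots.

Write $\overline T$ for the image of $T(F)$ in $L/L_+$. Each element of $L/L_+$ is uniquely a commuting product $su$, where $u\in\mathsf G(k)$ is unipotent and $s$ has semisimple image in $\mathsf G_{\rm ad}(k)$. Let $\mathsf C_s$ be the connected centralizer of $s$ in $\mathsf G$. The Deligne–Lusztig character formula ([DL76, Theorem 4.2], [Kal19, §3.4]) is
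$$\mathrm{tr}\,\kappa(su)=\frac{\varsigma(\mathsf G)\varsigma(\mathsf T)}{|\mathsf C_s(k)|}\sum_{h\in\mathsf G(k),\ h^{-1}sh\in\overline T}\mu(h^{-1}sh)\,Q^{\mathsf C_s}_{h\mathsf Th^{-1}}(u).\tag{5.1.2}$$

Finally, if $\vartheta$ acts on $\mathsf C$, then [Lus90, Theorem 3.4] gives
$$\sum_{u\in\mathsf C(k)^\vartheta\text{ unipotent}}Q_{\mathsf S}^{\mathsf C}(u)=\frac{\varsigma(\mathsf S)}{|\mathsf S(k)|}\sum_{c}\varsigma\big(Z_{\mathsf C}((c\mathsf Sc^{-1})^{\vartheta,\circ})\big),\tag{5.1.3}$$
where $c$ runs over the elements of $\mathsf C(k)$ for which $c\mathsf Sc^{-1}$ is $\vartheta$-stable.

### 5.2 The reduction

Let $X_T$ be the set of $y\in X(F)$ such that $\vartheta_y(T)=T$ and $\theta$ is trivial on $T(F)_{0+}\cap H_y$.

For such $y$ we have $\theta\circ\vartheta_y=\theta^{-1}$ on $T(F)_{0+}$, so $\vartheta_y$ stabilizes each $G^i$. It also fixes the point $x$ of $T$. The character $\varphi\cdot(\varphi\circ\vartheta_y)$ is trivial on $T(F)_{0+}$ and on $G^0_{\rm sc}(F)$, hence on $L_+$. It follows that
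$$X_T=\{y\in X^0:\vartheta_y(T)=T\}.$$

For $y\in X_T$, put $\iota=-\vartheta_y|_T$. For $t\in T(F)\cap H_y$, let $\epsilon_y^-(t)$ be the product of the $\overline{\alpha(t)}$ over the symmetric $\Gamma$-orbits in $R^0\cap J$ with $\iota\alpha\in I\alpha$. Let $n(y)$ be the number of symmetric $\Gamma$-orbits in $R^0\cap J$ with $\vartheta_y\alpha\in I\alpha$.

**Proposition 5.2.1.** *We have $m(\pi,X)=\sum_y(-1)^{n(y)}$. The sum is over the $y\in T(F)\backslash X_T$ such that $\theta=\epsilon_j\epsilon_y^+\epsilon_y^-$ on $T(F)\cap H_y$.*

*Proof.* By (5.1.1) and Mackey's formula,
$$m(\pi,X)=\sum_{y\in L\backslash X^0}d_y,\qquad d_y=\dim\mathrm{Hom}_{\overline H}(\kappa\otimes\xi,\mathbb 1),$$
where $\overline H$ is the image of $L\cap H_y$ in $L/L_+$ and $\xi=\varphi\epsilon_y^+$. Fix $y$ and write $\vartheta=\vartheta_y$. By Section 2.2, $\overline H$ consists of all the $\vartheta$-fixed elements of $L/L_+$. It is therefore closed under Jordan decomposition.

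The character $\varphi\cdot(\varphi\circ\vartheta)$ is $\vartheta$-invariant and trivial on $L_+^\vartheta$, hence trivial on the pro-$p$ group $L_+$. It is also trivial on $G^0_{\rm sc}(F)$, so it kills the unipotent elements of $\mathsf G(k)$. Its restriction to $\overline H$ is $\xi^2$. As $p$ is odd, $\xi$ kills the unipotent elements of $\overline H$.

Let $\overline Z$ be the intersection of $\overline H$ with the image of $Z(G)(F)$. It has finite index in $\overline H$. We may assume that it acts trivially on $\kappa\otimes\xi$, since otherwise the orbit $Ly$ contributes to neither side. Average the character of $\kappa\otimes\xi$ over $\overline H/\overline Z$, using (5.1.2) and then (5.1.3), and replace $ch$ by $h$. This gives
$$d_y=\frac1{|\overline H/\overline Z|\,|\mathsf T(k)|}\sum_h\ \sum_{s\in(\overline H\cap h\overline Th^{-1})/\overline Z}\varsigma(\mathsf G)\,\varsigma\big(Z_{\mathsf C_s}((h\mathsf Th^{-1})^{\vartheta,\circ})\big)\,\mu(h^{-1}sh)\,\xi(s),$$
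where $h\in\mathsf G(k)$ is such that $h\mathsf Th^{-1}$ is $\vartheta$-stable.

The sign in this sum counts the symmetric Frobenius orbits of roots $b$ for which either $\vartheta b\ne-b$, or $\vartheta b=-b$ and $b(s)=-1$. If $\vartheta$ preserves a symmetric orbit, it acts there as a power of Frobenius of order at most two, hence as $\pm1$. So the symmetric orbits with $\vartheta b\ne\pm b$ occur in pairs. The sign is therefore $(-1)^n\epsilon^-(s)$. Here $n$ counts the symmetric orbits with $\vartheta b=b$, and $\epsilon^-(s)=\prod b(s)$ over the symmetric orbits with $\vartheta b=-b$.

It follows that $d_y$ is the sum of $(-1)^n$ over the double cosets $\overline Hh\overline T$ for which $s\mapsto\epsilon^-(s)\mu(h^{-1}sh)\xi(s)$ is trivial. Replacing $y$ by $h^{-1}y$, we obtain a sum over the $T(F)L_+$-orbits of points of $X^0$ whose involution stabilizes $\mathsf T$.

The maximally unramified elliptic maximal tori of $G^0$ with point $x$ and reduction $\mathsf T$ form the homogeneous space $L_+/T(F)_{0+}$ [Kal19, §3.4]. By Section 2.2, each of our orbits therefore meets $X_T$ in exactly one $T(F)$-orbit. At such a point, $n=n(y)$ and $\epsilon^-=\epsilon_y^-$, by the description of the roots of $\mathsf G$. ∎

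## 6 Comparison of the quadratic characters

### 6.1 Biquadratic roots

Let $\vartheta=-\iota$ be an involution of $T$ as in Section 4.3. For a complex root $\alpha$, let $F_0$ be the field of definition of $\{\pm\alpha,\pm\iota\alpha\}$. Through its action on $\alpha$, the group $D_\alpha=\mathrm{Gal}(F_\alpha/F_0)$ embeds in $\{1,-1,\iota,\vartheta\}$. When $\iota$ or $\vartheta$ occurs, we denote the corresponding field automorphism by $\gamma_\iota$ or $\gamma_\vartheta$. The fixed field of $\gamma_\vartheta$ is $F_\alpha^\vartheta$. For $t\in T^\vartheta(F)$, the unit $\alpha(t)$ is fixed by $\gamma_\vartheta$ and inverted by $\gamma_\iota$ and $\tau$.

We call $\alpha$ *biquadratic* if $|D_\alpha|=4$. Since $p$ is odd, the inertia subgroup of $D_\alpha$ then has order two. We say that $\alpha$ has *type* $\iota$, $\vartheta$ or $-1$ according to its generator. The roots in the first product of (4.3.1) are exactly those of type $\iota$.

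**Lemma 6.1.1.** *Let $\vartheta=\vartheta_y$ with $y\in X_T$, and let $\alpha$ be biquadratic. Then $f_j(\alpha)=1$. If $\alpha$ has type $\iota$, then $\alpha\in J$. If $\alpha$ has type $\vartheta$ and $r_\alpha>0$, then $\alpha\notin J$.*

*Proof.* The map $\vartheta\gamma_\vartheta$ is a semilinear involution of the line $\mathfrak g_\alpha(F_\alpha)$. Computing $c_\alpha$ with a fixed vector gives $c_\alpha\in F_\alpha^\vartheta\cap F_{\pm\alpha}=F_0$. The character $\omega_{F_\alpha/F_{\pm\alpha}}=\omega_{F_\alpha^\vartheta/F_0}\circ\mathrm{Nm}_{F_{\pm\alpha}/F_0}$ is trivial on $F_0^\times$. Hence $f_j(\alpha)=1$.

Since $\theta|_{T(F)_{0+}}$ is $\iota$-invariant, we may take $a_{\iota\alpha}=a_\alpha$ when $r_\alpha>0$. Then $\gamma_\iota a_\alpha=a_\alpha$ and $\gamma_\vartheta a_\alpha=-a_\alpha$. So $e_\alpha r_\alpha$ is even in type $\iota$, and it is odd in type $\vartheta$ when $r_\alpha>0$. Now use (3.2.1). ∎

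### 6.2 The representation side

**Proposition 6.2.1.** *For $y\in X_T$ and $\vartheta=\vartheta_y$, we have $\epsilon_j\epsilon^+_y\epsilon^-_y=\mathfrak e_j$ on $T^\vartheta(F)$.*

*Proof.* We compare the contributions of the orbits $\mathcal O=\Sigma\alpha$. Let $t\in T^\vartheta(F)$ and put $u=\overline{\alpha(t)}$.

An orbit in $R^0$ contributes to the left side only through $\epsilon_y^-$. It gives $u$ if $\alpha\in J$ is symmetric and $\iota\alpha\in I\alpha$, and it gives $1$ otherwise. This agrees with (4.3.1), by (3.2.1) for real roots and by Lemma 6.1.1 for complex roots.

Now let $\mathcal O\subset R\setminus R^0$, and take $a_{\iota\alpha}=a_\alpha$. The part $\mathfrak W_{\mathcal O}$ of $\mathfrak W$ is zero if $\alpha\notin J$. Otherwise it has one $k_\alpha$-line for each $\Gamma$-orbit in $\mathcal O$. It carries the $T(F)$-invariant symplectic form obtained by reducing
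$$\sum_{\beta\in\mathcal O}a_\beta\,[Y_\beta,Y'_{-\beta}]/H_\beta.$$
Since $a_{\vartheta\beta}=-a_\beta$, the involution $\vartheta$ multiplies this form by $-1$.

*Case 1: $\vartheta\mathcal O\ne\mathcal O$.* We have $\epsilon_{\mathcal O}(t)=\epsilon_{\vartheta\mathcal O}(t)$, so these factors cancel. The space $(\mathfrak W_{\mathcal O}\oplus\mathfrak W_{\vartheta\mathcal O})^\vartheta$ is isomorphic to the symplectic space $\mathfrak W_{\mathcal O}$, on which $t$ has determinant $1$. The pair contributes $1$ to both sides.

*Case 2: $\vartheta\mathcal O=\mathcal O$ and $\alpha$ is asymmetric.* We must show that the left side receives $1$. We may assume $\alpha\in J$, so that $\epsilon_{\mathcal O}(t)=\mathrm{sgn}_{k_\alpha^\times}(u)$. The element $t$ acts on the two lines of $\mathfrak W_{\mathcal O}$ by $u$ and $u^{-1}$. There are three possibilities.

* The involution $\vartheta$ exchanges the lines. Then $\mathfrak W_{\mathcal O}^\vartheta$ is isomorphic to either one. It contributes $\mathrm{sgn}_{k^\times}(\mathrm{Nm}\,u)=\mathrm{sgn}_{k_\alpha^\times}(u)$, which cancels $\epsilon_{\mathcal O}(t)$.
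* We have $\vartheta\in D_\alpha$ and $F_\alpha/F_\alpha^\vartheta$ is ramified. Then $\vartheta$ acts on each line by a sign. The signs are opposite, because $\vartheta$ negates the form. So $\mathfrak W^\vartheta_{\mathcal O}$ is one of the lines, and the same cancellation occurs.
* We have $\vartheta\in D_\alpha$ and $F_\alpha/F_\alpha^\vartheta$ is unramified. Then $u$ lies in the subfield of index two, so it is a square in $k_\alpha$. Each line has a fixed line over that subfield, and the two determinants are inverse to each other. Both factors are $1$.

*Case 3: $\vartheta\mathcal O=\mathcal O$ and $\alpha$ is symmetric.* Then $\alpha$ is real or biquadratic.

If $\alpha$ is ramified, then $\mathfrak W_{\mathcal O}=0$. The left side receives $f_j(\alpha)$ when $u=-1$, and $1$ otherwise. This agrees with (4.3.1), by definition for real roots and by Lemma 6.1.1 for type $-1$.

If $\alpha$ has type $\vartheta$, then $\alpha\notin J$, and both sides receive $1$.

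There remain the unramified roots that are real or of type $\iota$. Here $u=\pm1$. The right side receives $u$ if $\alpha\in J$, and $1$ otherwise. If $\alpha\notin J$, the left side also receives $1$. If $\alpha\in J$, then $\vartheta$ acts on the line $\mathfrak W_{\mathcal O}$ semilinearly for $k_\alpha/k_{\pm\alpha}$. With $q=|k_{\pm\alpha}|$, the left side receives
$$\mathrm{sgn}_{k_\alpha^1}(u)\,\mathrm{sgn}_{k_{\pm\alpha}^\times}(u)=u^{(q+1)/2}u^{(q-1)/2}=u.\qquad∎$$

### 6.3 The parameter side

Fix an $\iota$-structure on $T$.

**Definition 6.3.1.** Tame $\chi$-data are *adapted* if $\chi_{\iota\alpha}=\chi_\alpha$ for all $\alpha$, and if $\chi_\alpha$ is trivial on $(F_\alpha^\vartheta)^\times$ whenever $\alpha$ is complex and $\vartheta\in D_\alpha$.

Adapted data exist. At asymmetric roots we take the trivial character, and only the biquadratic roots then need an argument. For these, $\omega_{F_\alpha/F_{\pm\alpha}}$ is trivial on $F_0^\times$. It thus extends to a quadratic character of $F_{\pm\alpha}^\times(F_\alpha^\vartheta)^\times$ that is trivial on the second factor. Any tame extension to $F_\alpha^\times$ is inverted by $\tau$ and by $\gamma_\vartheta$, hence fixed by $\gamma_\iota$, as required.

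For $\iota$-invariant $\zeta$-data and $t\in T^\flat(F)$, formula (3.1.1) becomes
$$\zeta(t)=\prod_{D_\alpha=\{1,\vartheta\}}\zeta_\alpha(\alpha(t))\prod_{\alpha\text{ biquadratic}}\zeta_\alpha(\delta_\alpha),\qquad\delta_\alpha\in(F_\alpha^\vartheta)^\times,\tag{6.3.2}$$
with products over $\Sigma$-orbits of complex roots. Indeed, real roots are trivial on $t$, and distinct orbits $\mathcal O$ and $\iota\mathcal O$ give inverse factors. If $D_\alpha=\{1,\iota\}$, then $\alpha(t)=v/\gamma_\iota v$ for some $v$, and $\zeta_\alpha$ is $\gamma_\iota$-invariant. For biquadratic $\alpha$, Hilbert 90 for $F_\alpha^\vartheta/F_0$ lets us take $\delta_\alpha$ in $F_\alpha^\vartheta$.

**Proposition 6.3.3.** *Let $\chi$ be adapted. Then $\iota$ is compatible with $\theta$ if and only if $\theta_\chi$ is trivial on $T^\flat(F)$.*

*Proof.* Either condition makes $\theta|_{T(F)_{0+}}$ invariant under $\iota$. We may therefore assume that $a_{\iota\alpha}=a_\alpha$ outside $R^0$, so that $\chi'$ is $\iota$-invariant. It suffices to show that (6.3.2), applied to $\chi'/\chi$, equals $\mathfrak e^\flat$. The first product is trivial, and a biquadratic root contributes $\chi'_\alpha(\delta_\alpha)$.

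In type $\vartheta$, the character $\chi'_\alpha$ is unramified quadratic and $F_\alpha/F_\alpha^\vartheta$ is ramified. The contribution is $1$.

In type $\iota$, the character $\chi'_\alpha$ is unramified quadratic, $F_\alpha/F_\alpha^\vartheta$ is unramified, and $F_\alpha^\vartheta/F_0$ is ramified. The contribution is $(-1)^{e_\alpha\mathrm{val}(\delta_\alpha)}=\overline{\delta_\alpha/\tau\delta_\alpha}=\overline{\alpha(t)}$.

In type $-1$, the extensions $F_{\pm\alpha}/F_0$ and $F_\alpha/F_\alpha^\vartheta$ are unramified. On units $\chi_\alpha'$ is $\mathrm{sgn}_{k_\alpha^\times}$, which kills the units of $F_\alpha^\vartheta$. Let $\Delta\in F_{\pm\alpha}$ be a unit of trace zero in $F_0$. By (FQ),
$$\chi'_\alpha(2a_\alpha\Delta)=\varepsilon(\omega_{F_\alpha/F_{\pm\alpha}})\,\omega_{F_\alpha/F_{\pm\alpha}}(\Delta)=1.$$
The element $2a_\alpha\Delta$ lies in $F_\alpha^\vartheta$ and has odd normalized valuation. Since $\chi'_\alpha$ is also trivial on $F_0^\times$, it is trivial on $(F_\alpha^\vartheta)^\times$. The contribution is $1$. ∎

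## 7 Lifting regular supercuspidal parameters

In this section $\vartheta$ is quasi-split. Given an $\iota$-structure on $T$, we may conjugate $\phi$ by the normalizer of $\widehat T$ so that the structure is $\iota$ itself. Then $w\in W_F$ acts on $\widehat T$ through $\omega(w)\rtimes w$, with $\omega(w)\in\Omega^\iota$. Positivity of roots refers to $\widehat B$, and is preserved by $\iota$.

### 7.1 $L$-embeddings for adapted $\chi$-data

We recall the form of $s_\chi$ from [LS87, §§2.1, 2.4–2.6]. In $\widehat G_{\rm sc}\rtimes W_F$, one has
$$s_\chi(w)=\prod_{\alpha>0}\widehat\alpha(\rho_\alpha(w))\cdot n(\omega(w))\rtimes w,$$
where $n$ is the Tits section and $\rho_{-\alpha}=\rho_\alpha^{-1}$. We need two properties of the functions $\rho_\alpha$.

* One has $\rho_\alpha(vw)=t_\alpha(v,w)\rho_\alpha(v)\rho_{v^{-1}\alpha}(w)$. Here $t_\alpha(v,w)=-1$ if the signs of $\alpha$, $v^{-1}\alpha$, $(vw)^{-1}\alpha$ alternate, and $t_\alpha(v,w)=1$ otherwise.
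* The restriction of $\rho_\alpha$ to $W_{F_\alpha}$ is $\chi_\alpha$.

The first is [LS87, Lemma 2.5.A] for the lattice $\mathbb Z[R]/([\alpha]+[-\alpha])$. The second follows from the defining formula, since a change of gauge does not affect the $\alpha$-component at elements fixing $\alpha$.

**Proposition 7.1.1.** *If $\chi$ is adapted, then a $\widehat T_{\rm sc}$-conjugate of $s_\chi$ takes values in $\widehat G'_X\rtimes W_F$.*

*Proof.* Let $U$ be the torus of families $(u_\alpha)$, indexed by the complex roots, such that $u_{-\alpha}=u_\alpha^{-1}$ and $u_{\vartheta\alpha}=u_\alpha$. There is an equivariant homomorphism
$$U\to\widehat T_{\rm sc}/\widehat T_{\rm sc}^\iota,\qquad u\mapsto\prod\widehat\alpha(u_\alpha),$$
where the product is over the positive complex roots modulo $\iota$. For $\omega\in\Omega^\iota$, define $d(\omega)\in U$ by $d_\alpha(\omega)=1$ if $\alpha$ and $\omega^{-1}\alpha$ have the same sign, and $d_\alpha(\omega)=-1$ otherwise. This is a cocycle.

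We claim that $n(\omega)\in d(\omega)\widehat G'_X$. Every $\omega\in\Omega^\iota$ is a product, with lengths adding, of longest elements attached to $\iota$-orbits of simple roots [Ste68]. So it suffices to check these elements.

* For a real simple root, $n(s_\alpha)$ lies in $\widehat G'_X$.
* For an orthogonal pair, $\widehat G'_X$ contains $n(s_\alpha)^{-1}n(s_{\iota\alpha})=\widehat\alpha(-1)\,n(s_\alpha s_{\iota\alpha})$.
* For an adjacent pair, the Tits lift in $\mathrm{SL}_3$ is antidiagonal with entries $1,-1,1$. Its product with $\widehat\alpha(-1)=\mathrm{diag}(-1,-1,1)$ lies in the $\mathrm{SL}_2$ of the highest root.

This proves the claim.

The real roots contribute only elements of $\widehat T_{\rm sc}^\iota$ to $s_\chi$. We conclude that
$$s_\chi(w)\in c(w)\,\widehat G'_X\rtimes w,\qquad c_\alpha(w)=d_\alpha(\omega(w))\,\rho_\alpha(w)\,\rho_{\vartheta\alpha}(w).$$
Since $t_\alpha=t_{\vartheta\alpha}$, the map $c$ is a cocycle in $U$. It remains to prove that it is a coboundary.

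The module $U$ is a product of modules induced from copies of $\mathbb C^\times$ for the groups $W_{F_0}$. The stabilizer $W'$ of $\{\alpha,\vartheta\alpha\}$ has index at most two in $W_{F_0}$ and acts trivially on $\mathbb C^\times$. The other coset, if there is one, acts by inversion. For this action $H^1(\mathbb Z/2,\mathbb C^\times)=0$. By Shapiro's lemma and inflation–restriction, it is therefore enough to show that $c_\alpha$ is trivial on $W'$.

On $W_{F_\alpha}$ we have $c_\alpha=\chi_\alpha\chi_{\vartheta\alpha}=1$. Suppose that $w\alpha=\vartheta\alpha$. The roots $\alpha$ and $\vartheta\alpha$ have opposite signs, so $d_\alpha(\omega(w))=t_\alpha(w,w)=-1$. Hence
$$c_\alpha(w)=\rho_\alpha(w^2)=\chi_\alpha(w^2).$$
The element $w^2$ is the transfer of $w$ to $W_{F_\alpha}$, so it corresponds to an element of $(F_\alpha^\vartheta)^\times$. As $\chi$ is adapted, $c_\alpha(w)=1$. ∎

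We denote the resulting homomorphism $W_F\to{}^LG_X$ by $s_X$.

### 7.2 The set of lifts

**Proposition 7.2.1.** *The parameter $\phi$ has a lift if and only if some $\iota$-structure is compatible with $\theta$. In that case the number of lifts is the order of the cokernel of $T(F)\to A^\flat(F)$. The centralizer of each lift is $(\widehat A^\flat)^\Gamma$, with its natural map to $\widehat T^\Gamma$.*

*Proof.* Let $\phi_X$ be a lift, and let $\phi'$ be its image in ${}^LG$. We first arrange that the torus of $\phi'$ is $\widehat T$.

The finite $p$-group defined by $\phi_X(P)$ normalizes a maximal torus of $\widehat G_X$. It lies in that torus because $p\nmid|\Omega^\iota|$. Let $\widehat M_X$ be its connected centralizer. Inertia acts on $\widehat M_X$ through a finite cyclic group, so it preserves a Borel pair [Ste68]. After conjugation, the torus of this pair is $\widehat A^\flat$, and it contains the above $p$-group. The sum $\lambda$ of the positive coroots of the pair is fixed by inertia.

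Let $\widehat M'$ and $C'$ be the groups of Section 3.1 for $\phi'$. By Section 4.1, each root of $\widehat M'$ restricts to a root of $\widehat M_X$ or to half of one. Hence the centralizer of $\lambda$ in $\widehat M'$ is $\widehat T$. Since $\lambda$ maps into $C'$, the torus of $\phi'$ is $\widehat T$. In particular, $\phi_X$ normalizes $\widehat A^\flat$.

We now have $\phi'=\mathrm{Ad}(g)\phi$ with $g$ normalizing $\widehat T$, and $g^{-1}\iota g$ is an $\iota$-structure on $T$. Choose adapted $\chi$ for this structure. Then $\phi_Xs_X^{-1}$ is a cocycle in $\widehat A^\flat$. It corresponds to a character $\theta_X$ of $A^\flat(F)$ whose pullback to $T(F)$ is $\theta_\chi$. So $\theta_\chi$ is trivial on $T^\flat(F)$, and the structure is compatible with $\theta$ by Proposition 6.3.3.

Conversely, suppose that $\iota$ itself is a compatible structure. By Proposition 6.3.3, $\theta_\chi$ is the pullback of a character $\theta_X$ of $A^\flat(F)$. Each such $\theta_X$ gives a lift, obtained by multiplying $s_X$ by the cocycle of $\theta_X$.

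Every lift arises in this way. Indeed, the compatible structure is unique, so the element $g$ above maps into $\Omega^\iota$. After conjugation in $\widehat G_X$ we may therefore take $g\in\widehat T$.

Finally, an element of $\widehat G_X$ that conjugates one of these lifts to another maps into $\widehat T S_\phi=\widehat T$. It therefore lies in $\widehat A^\flat$. This shows that distinct $\theta_X$ give distinct lifts, and it also determines the centralizer. ∎

## 8 Proof of the theorems

### 8.1 The general case

*Proof of Theorem 4.3.3.* Part (2) follows from Proposition 7.2.1 and Lemma 4.3.2.

By Proposition 6.2.1, a point $y\in X_T$ contributes to Proposition 5.2.1 exactly when $\theta=\mathfrak e_j$ on $T^{\vartheta_y}(F)$. For such $y$, the involution $-\vartheta_y|_T$ is compatible with $\theta$. Lemma 4.3.2(2) then shows that $n(y)=0$ and that $\vartheta_y$ fixes no root. So $\vartheta$ is quasi-split, and $-\vartheta_y|_T$ is the compatible $\iota$-structure. Together with (2), this proves (1).

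Now fix the compatible structure. We have shown that $m(\pi,X)=0$ unless $\theta=\mathfrak e_j$ on $T^\vartheta(F)$, and that otherwise
$$m(\pi,X)=|T(F)\backslash\mathcal Y(F)|,\qquad\mathcal Y=\{y\in X:\vartheta_y\circ j=j\circ\vartheta\}.$$

Take $j_0$ as in Lemma 4.2.2, and write $j=\mathrm{Ad}(g)j_0$ over $\overline F$. By part (2) of that lemma, $\mathcal Y=gj_0(T)H/H$. This is a torsor under $T/T^\vartheta\cong A$. So the number of orbits is $[A(F):N(T(F))]$ if the torsor is trivial, and zero otherwise.

We compute its class. Write $g^{-1}z_\sigma\sigma(g)=j_0(t_\sigma)$, so that $t_\sigma$ represents $\mathrm{inv}(j_0,j)$. The Galois action on $X$ sends $gH$ to
$$z_\sigma\sigma(g)z_\sigma^{-1}H=g\,j_0(t_\sigma t_\sigma'^{-1})H,$$
with $t'_\sigma$ as in (4.2.3). The class of $\mathcal Y$ is therefore $N(\mathrm{inv}(j_0,j))\,\nu_X^{-1}$. It may be tested after inflation to $\mathcal E$, which is injective on $H^1(F,A)$.

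It remains to show that $N(\mathrm{inv}(j_{\mathfrak w},j_0))=1$. By Lemmas 4.2.2(1) and 4.3.2(3), each of the two embeddings has trivial splitting invariant for some $\iota$-invariant $a$-data. Let $(b_\alpha)$ be the ratio of these data, and choose an $\iota$-stable positive system. By (S1) and (S2), the relative position of the embeddings is represented, up to inversion, by
$$b(\sigma)=\prod_{\alpha>0,\ \sigma^{-1}\alpha<0}\alpha^\vee(b_\alpha).$$
This cocycle is fixed by $\iota$. Put $B=\prod_{\alpha>0}\alpha^\vee(b_\alpha)$. Since $b_{-\alpha}=b_\alpha$, we get
$$N(b(\sigma))=b(\sigma)^2=B/\sigma(B).$$
The element $B$ comes from the connected group $T_{\rm sc}^\iota$, so it lies in $A$. Hence $N(b)$ is a coboundary in $A$. ∎

### 8.2 Spaces without roots of type $N$

Assume that $\vartheta$ is quasi-split and $\Lambda=\Lambda^\flat$, so that $T^\flat=T^\vartheta$ and $A^\flat=A$. Let $\Delta_{\rm re}$ be the set of $\iota$-fixed simple roots. For $\alpha\in\Delta_{\rm re}$, let $F(\alpha)$ be its field of definition as a root of $T_0$.

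The root of $\widehat G_X$ attached to $\alpha$ is $N\circ\alpha^\vee=2\alpha^\vee\in2X_*(A)$. A root that is divisible by two is a long root of a symplectic direct factor. So $\widehat G_X$ has a direct factor $\mathrm{Sp}(V_\alpha)$, and the weights of $V_\alpha$ are the $\beta^\vee$ with $\beta\in\Omega^\iota\alpha$.

The group $W_{F(\alpha)}$ fixes the long simple root vector of this factor and multiplies the others by signs. It therefore acts by conjugation by diagonal symplectic matrices with entries $\pm1$, which we normalize to be trivial on the weight $\alpha^\vee$. In this way each lift $\phi_X$ makes $V_\alpha$ a symplectic representation of $W_{F(\alpha)}$.

Let $\alpha_A$ be the character of $A$ with $\alpha_A\circ N=\alpha$. Then $\alpha_A^2=\alpha|_A$, so $\alpha_A$ takes the values $\pm1$ on $Z_X$. It is trivial on $N(Z)$. Hence $\omega_\alpha=\alpha_A(\nu_X)$ is a quadratic character of $W_{F(\alpha)}$. It plays the role of the geometric cocycle of [Les24].

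The other simple coroots of $\widehat G_X$ are restrictions to $A$ of roots, so they are trivial on $Z_X$. Put
$$m_\alpha=\prod_{\beta\in\Omega^\iota\alpha/\pm}\beta^\vee(-1)\in A.$$
We have $\alpha_A(m_\alpha)=-1$, and all other simple coroots kill $m_\alpha$. Thus $\nu_X=\nu_0\nu_1$, where $\nu_1(\sigma)$ is the product of the $m_\alpha$ with $\alpha_A(\nu_\sigma)=-1$. The factor $\nu_0$ takes values in the center of the quasi-split group dual to $\widehat G_X$. Neither factor depends on $\phi$.

Let $S_{\phi_X}^+$ be the preimage of the centralizer $\widehat A^\Gamma$ in the dual of $A/N(Z)$. For $s\in S^+_{\phi_X}$, let $V_\alpha^s$ be its $(-1)$-eigenspace, and define
$$\varepsilon_X(s)=\langle\nu_0,s\rangle\prod_{\alpha\in\Delta_{\rm re}/\Gamma}\varepsilon(V_\alpha^s)\,\varepsilon(V_\alpha^s\otimes\omega_\alpha)\,\omega_\alpha(-1)^{\frac12\dim V_\alpha^s}.\tag{8.2.1}$$

**Theorem 8.2.2.** *We have $m(\pi,X)=\sum_{\phi_X}\dim\mathrm{Hom}_{S_{\phi_X}^+}(\eta,\varepsilon_X)$, where the sum is over the lifts of $\phi$.*

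*Proof.* We may assume that a lift exists. The condition $\theta=\mathfrak e_j$ of Theorem 4.3.3 then holds, and Proposition 7.2.1 gives $[A(F):N(T(F))]$ lifts. The pullback of $\eta$ to $S^+_{\phi_X}$ is $N(\eta)$. So it suffices to prove that $\langle\nu_1,s\rangle$ is the product in (8.2.1).

The roots $\beta\in\Omega^\iota\Delta_{\rm re}$ are linearly independent up to sign. By ellipticity each Galois orbit has sum zero, so each $\beta$ is symmetric. Write $F_\beta=F_{\pm\beta}(\sqrt{d_\beta})$. For $\beta\in\Omega^\iota\alpha$, put $\omega_\beta=\omega_\alpha\circ\mathrm{Nm}_{F_{\pm\beta}/F(\alpha)}$.

The coroot $\beta^\vee$ maps the norm-one torus $U_\beta$ of $F_\beta/F_{\pm\beta}$ to $A$. The class $\nu_1$ is the product, over the orbits of $\beta$, of the corestrictions of the images of $\omega_\beta\in H^1(F_{\pm\beta},\mu_2)$. The map from this group to $H^1(F_{\pm\beta},U_\beta)$ is the projection from square classes to norm classes. By the symmetry of the Hilbert symbol,
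$$\langle\nu_1,s\rangle=\prod_{\beta:\ \beta^\vee(s)=-1}\omega_\beta(d_\beta),$$
where the product is over Galois orbits.

On the other hand, $V_\alpha^s$ is the sum of representations $\mathrm{Ind}_{F_\beta}^{F(\alpha)}\mu_\beta$ over the orbits in $\Omega^\iota\alpha$ with $\beta^\vee(s)=-1$. As it is symplectic, $\mu_\beta$ restricts to $\omega_{F_\beta/F_{\pm\beta}}$ on $F_{\pm\beta}^\times$. By inductivity of root numbers in degree zero, we are reduced to
$$\varepsilon(\mu_\beta\cdot\omega_\beta\circ\mathrm{Nm}_{F_\beta/F_{\pm\beta}})/\varepsilon(\mu_\beta)=\omega_\beta(-d_\beta).$$

If $\mu_\beta$ has positive depth, the element $a$ in (D) can be taken of trace zero, because $\mu_\beta\circ\tau=\mu_\beta^{-1}$. Its norm is $-d_\beta$ up to a square, and the identity follows.

Suppose that $\mu_\beta$ is tame. The group $W_{F_\beta}$ acts by $\mu_\beta^2$ on a root line of $\widehat{\mathfrak g}$. This character is ramified, since otherwise summing over an inertia orbit would give a $\phi(I)$-fixed vector outside $\mathrm{Lie}(\widehat T)$. It follows that $F_\beta/F_{\pm\beta}$ is unramified, and that both characters in the quotient have conductor one. Twisting both by the unramified quadratic character does not change the quotient, and makes them trivial on $F_{\pm\beta}^\times$. Now (FQ), with $\Delta=\sqrt{d_\beta}$, gives the identity. ∎

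## 9 Examples

### 9.1 Galois pairs

Let $G=\mathrm{Res}_{E/F}H_E$, with $H$ quasi-split and $E/F$ any quadratic extension. There are no real roots. Multiplying an $F$-pinning of $H$ by an element of $E$ of trace zero gives a Whittaker datum of the kind required by Prasad. For it, $\vartheta=\vartheta_0$, so $\varepsilon_X=1$. Theorem 8.2.2 is then Prasad's formula, written for the trivial character of $H(F)$.

Section 6 also gives the identity of four characters conjectured in [Wan22, §7], with the Hakim–Murnaghan character taken to be $\epsilon^+\epsilon^-$. Wang's base-changed $\chi$-data $\chi_{\rm BC}$ are $\iota$-invariant, and they restrict to $\omega_{F_\alpha/F_\alpha^\vartheta}$ on $F_\alpha^\vartheta$. By (6.3.2) and [Wan22, §5.3], their ratio to adapted data gives Prasad's character $\omega_{H(F),E}$ on $T^\vartheta(F)$. The character attached to $\chi_{\rm BC}/\chi'$ is therefore
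$$\omega_{H(F),E}\cdot\mathfrak e_j=\omega_{H(F),E}\cdot\epsilon_j\epsilon^+\epsilon^-.$$

### 9.2 Unitary Friedberg–Jacquet periods and their twists

Let $G$ be a unitary group in $2n$ variables for $E/F$, viewed as a pure inner twist. Let $\delta\in\mathrm{Lie}(G)(F)$ have trace zero and satisfy $\delta^2=d\in F^\times$, and put $\vartheta=\mathrm{Ad}(\delta)$. If $F(\sqrt d)=E$, then $H$ is a product of two unitary groups in $n$ variables. If $d=1$, then $H(F)=\mathrm{GL}_n(E)$. Let $\omega_d$ be the quadratic character attached to $d$.

**Corollary 9.2.1.** *The multiplicity $m(\pi,X)$ is the number of isomorphism classes of symplectic representations $M$ of $W_F$ such that $M|_{W_E}\cong\phi|_{W_E}$ and*
$$\eta(s)=\varepsilon(M^s)\,\varepsilon(M^s\otimes\omega_d)\,\omega_d(-1)^{\frac12\dim M^s}$$
*for all $s$ in the centralizer of $M$ in $\mathrm{Sp}_{2n}(\mathbb C)$.*

*Proof.* Here $\iota=-w_0$, $\Lambda=\Lambda^\flat$ and $\widehat G_X=\mathrm{Sp}_{2n}(\mathbb C)$. In particular $\nu_0=1$. The representation $V_\alpha$ of the middle simple root identifies ${}^LG_X$ with $\mathrm{Sp}_{2n}(\mathbb C)\times W_F$. A parameter of a unitary group is determined by its restriction to $W_E$, so the lifts are the representations $M$ in the statement.

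We have $\vartheta_0=\mathrm{Ad}(\delta_0)$, with $\delta_0=\mathrm{diag}(1,-1,\dots,1,-1)\in\mathrm{Lie}(G^*)(F)$. We may assume that $\delta=\sqrt d\,\delta_0$. The rationality of $\delta$ then gives $\nu_\sigma=\sqrt d/\sigma\sqrt d$, so $\omega_\alpha=\omega_d$. Now apply Theorem 8.2.2. ∎

### 9.3 Split involutions

Suppose that $\vartheta$ acts by inversion on some maximal torus over $\overline F$. Then $\iota=1$, all roots are real, and $N(t)=t^2$. Theorem 4.3.3 gives $m(\pi,X)=|T(F)/T(F)^2|$ when
$$\eta^2=\nu_X\qquad\text{and}\qquad\theta(t)=\prod_{\alpha\in R_{\rm sym}/\Gamma,\ \alpha(t)=-1}s_j(\alpha)\quad\text{for all }t\in T(F)[2],$$
and $m(\pi,X)=0$ otherwise.

For $\mathrm{GL}_n/\mathrm O_n$, the group $T(F)$ is the multiplicative group of a field. The multiplicity is $4$ if $\theta(-1)=1$ and $0$ otherwise, in agreement with [Hak13].

**Corollary 9.3.1.** *Let $\vartheta$ be a split involution of a group of type $G_2$ or $E_8$. If $\theta\ne\mathfrak e_{j_{\mathfrak w}}$ on $T(F)[2]$, then no member of the packet occurs on $X$. Otherwise $m(\pi,X)=|S_\phi[2]|$ when $\eta^2=1$, and $m(\pi,X)=0$ when $\eta^2\ne1$.*

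*Proof.* The center is trivial, so $\nu_X=1$. Passing from $j_{\mathfrak w}$ to $j$ multiplies $c_\alpha$ by the image of $\eta$ in $H^1(F_{\pm\alpha},U_\alpha)$; compare [Kal15, §4]. Hence, for $t=\lambda(-1)\in T(F)[2]$ with $\lambda\in X_*(T)$,
$$\mathfrak e_j(t)/\mathfrak e_{j_{\mathfrak w}}(t)=\eta\Big(\prod_{\alpha>0}\widehat\alpha(-1)^{\langle\alpha,\lambda\rangle}\Big).$$
The asymmetric orbits may be included in this product because their sums vanish.

Let $(\ ,\ )$ be the invariant integral form on $X_*(T)$ for which short coroots have square length $2$. Then
$$\sum_{\alpha>0}\langle\alpha,\lambda\rangle\langle\alpha,\lambda'\rangle=h^\vee(\lambda,\lambda').$$
The dual Coxeter number $h^\vee$ is $4$ or $30$, so $\sum_{\alpha>0}\langle\alpha,\lambda\rangle\alpha$ lies in $2X^*(T)$. Thus $\mathfrak e_j$ does not depend on $j$.

Finally, $T(F)$ is compact with an open pro-$p$ subgroup, so $|T(F)/T(F)^2|=|T(F)[2]|$. The form has odd discriminant, so it identifies $T(F)[2]$ with $\widehat T[2]^\Gamma=S_\phi[2]$. ∎

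## References

[BZSV24] D. Ben-Zvi, Y. Sakellaridis, A. Venkatesh, *Relative Langlands duality*, arXiv:2409.04677.

[Del73] P. Deligne, *Les constantes des équations fonctionnelles des fonctions $L$*, Lecture Notes in Math. 349 (1973).

[DL76] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).

[FKS23] J. Fintzen, T. Kaletha, L. Spice, *A twisted Yu construction, Harish-Chandra characters, and endoscopy*, Duke Math. J. 172 (2023).

[FQ73] A. Fröhlich, J. Queyrut, *On the functional equation of the Artin $L$-function for characters of real representations*, Invent. Math. 20 (1973).

[Hak13] J. Hakim, *Tame supercuspidal representations of $\mathrm{GL}_n$ distinguished by orthogonal involutions*, Represent. Theory 17 (2013).

[Hak17] J. Hakim, *Distinguished cuspidal representations over $p$-adic and finite fields*, arXiv:1703.08861.

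[Hak18] J. Hakim, *Distinguished regular supercuspidal representations and inductive constructions of representations*, arXiv:1808.03982.

[HL12] J. Hakim, J. Lansky, *Distinguished tame supercuspidal representations and odd orthogonal periods*, Represent. Theory 16 (2012).

[HM08] J. Hakim, F. Murnaghan, *Distinguished tame supercuspidal representations*, Int. Math. Res. Pap. (2008).

[Kal15] T. Kaletha, *Epipelagic $L$-packets and rectifying characters*, Invent. Math. 202 (2015).

[Kal16] T. Kaletha, *Rigid inner forms of real and $p$-adic groups*, Ann. of Math. 184 (2016).

[Kal19] T. Kaletha, *Regular supercuspidal representations*, J. Amer. Math. Soc. 32 (2019).

[Kot99] R. Kottwitz, *Transfer factors for Lie algebras*, Represent. Theory 3 (1999).

[KR71] B. Kostant, S. Rallis, *Orbits and representations associated with symmetric spaces*, Amer. J. Math. 93 (1971).

[KS17] F. Knop, B. Schalke, *The dual group of a spherical variety*, Trans. Moscow Math. Soc. 78 (2017).

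[Les24] S. Leslie, *Symmetric varieties for endoscopic groups*, arXiv:2401.09156.

[LS87] R. Langlands, D. Shelstad, *On the definition of transfer factors*, Math. Ann. 278 (1987).

[Lus90] G. Lusztig, *Symmetric spaces over a finite field*, The Grothendieck Festschrift III (1990).

[Pra15] D. Prasad, *A 'relative' local Langlands correspondence*, arXiv:1512.04347.

[PTB11] D. Prasad, R. Takloo-Bighash, *Bessel models for $\mathrm{GSp}(4)$*, J. Reine Angew. Math. 655 (2011).

[Ste68] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. Amer. Math. Soc. 80 (1968).

[SV17] Y. Sakellaridis, A. Venkatesh, *Periods and harmonic analysis on spherical varieties*, Astérisque 396 (2017).

[Wan22] C. Wang, *Distinction and quadratic base change for regular supercuspidal representations*, arXiv preprint (2022).

[WZ23] C. Wan, L. Zhang, *A conjecture for multiplicities of strongly tempered spherical varieties*, arXiv:2308.11425.

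[Zha20] C. Zhang, *Distinguished regular supercuspidal representations*, Math. Ann. 376 (2020).

[Zou20] J. Zou, *Supercuspidal representations of $\mathrm{GL}_n(F)$ distinguished by an orthogonal involution*, arXiv:2011.07349.
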